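\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\WF}{\overline{\mathfrak{n}}^{m}}
\newcommand{\up}{\underline{p}}
\newcommand{\uq}{\underline{q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}

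\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Weak local Arthur packets in any residue characteristic]
{Weak local Arthur packets and wavefront sets for classical groups in arbitrary residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F70, 22E50; Secondary 22E35}
\keywords{Local Arthur Packets, Weak Local Arthur Packets, Nilpotent Orbits, Wavefront Sets, Unitary Representations}

\begin{abstract}
Ciubotaru, Mason-Brown, and Okada conjectured that weak local Arthur packets are unions of local Arthur packets. The existing proofs require a large residue characteristic. We prove the conjecture for split symplectic and special orthogonal groups over every $p$-adic field, including $p=2$. On the way, we prove the upper bound in Jiang's wavefront set conjecture, in the closure ordering, for all local Arthur packets of quasi-split symplectic and special orthogonal groups and all $p$. We also compute, for all $p$, the geometric wavefront sets of their unipotent representations with real infinitesimal parameter. The main tool is an inequality between the exponents of a unitary representation and the wavefront sets of its Jacquet modules.
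\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be any prime and $F$ a finite extension of $\mathbb{Q}_p$. Let $G_n$ be the group of $F$-points of one of the quasi-split groups $\Sp_{2n}$, $\SO_{2n+1}$, $\SO_{2n}^{\alpha}$. To each local Arthur parameter
\[\psi: W_F\times \SL_2^D(\BC)\times \SL_2^A(\BC)\to {}^LG_n,\]
Arthur (\cite{Art13}) attached a finite set $\Pi_\psi$ of irreducible unitary representations of $G_n$. He also attached an $L$-parameter $\phi_\pi$ to each irreducible representation $\pi$. We take this classification as given. As is usual in it, representations, parameters and orbits of even orthogonal groups are considered up to conjugation by $\mathrm{O}_{2n}$.

Write $\OO_\psi^A$ and $\OO_\phi$ for the nilpotent orbits of the dual Lie algebra defined by $\psi|_{\SL_2^A}$ and $\phi|_{\SL_2}$, and $\lambda_\psi$, $\lambda_\phi$ for the infinitesimal parameters. Let $\Pi(G_n)_\lambda$ and $\Psi(G_n)_\lambda$ be the sets of irreducible representations and of local Arthur parameters with infinitesimal parameter $\lambda$. We denote the Aubert-Zelevinsky involution by $\pi\mapsto\wh\pi$ and the Barbasch-Vogan duality by $d_{BV}$.

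Near the identity, the character of $\pi$ has an expansion $\sum c_\OO(\pi)\wh\mu_\OO$ over the rational nilpotent orbits (\cite{HC99}). Consider the geometric orbits that contain some $\OO$ with $c_\OO(\pi)\ne0$. The maximal ones form the \emph{geometric wavefront set} $\WF(\pi)$, and we write $\WF(\pi)\le\OO'$ if all of them lie in the closure of $\OO'$. A parameter $\psi_0$ is \emph{basic} if it is trivial on $W_F\times\SL_2^D(\BC)$. This paper concerns the following two conjectures, which we state for $G_n$.

\begin{conj}[{\cite[Conjecture 3.1.2]{CMO22}}]\label{conj weak}
If $\psi_0$ is basic and $\lambda=\lambda_{\psi_0}$, then the weak local Arthur packet
\[\Pi_{\psi_0}^{\mathrm{Weak}}:=\{\pi\in\Pi(G_n)_\lambda \mid \WF(\pi)\le d_{BV}(\OO^A_{\psi_0})\}\]
is a union of local Arthur packets.
\end{conj}

\begin{conj}[Jiang, \cite{Jia14}]\label{conj Jiang}
Let $\psi$ be any local Arthur parameter of $G_n$.
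\begin{enumerate}
\item[(i)] Every $\pi\in\Pi_\psi$ satisfies $\WF(\pi)\le d_{BV}(\OO_\psi^A)$.
\item[(ii)] Some $\pi\in\Pi_\psi$ satisfies $d_{BV}(\OO_\psi^A)\in\WF(\pi)$.
\end{enumerate}
\end{conj}

For large $p$, Liu and Lo (\cite[Theorem 1.5]{LL23}) proved Conjecture \ref{conj weak} for $\Sp_{2n}$ and split $\SO_{2n+1}$. For split $\SO_{2n}$ they reduced it to Conjecture \ref{conj Jiang}(i). Gurevich and Okada (\cite{GO24}) treated the first two groups in parallel work, and Hazeltine, Liu, and Lo (\cite{HLL26}) completed the even orthogonal case. A version for microlocal packets, which includes exceptional groups, is due to Ciubotaru and Okada (\cite{CO26}; see also \cite{BL25}). All these works need $p$ to be large, because they rely on the wavefront set formula of \cite[Theorem 1.4.1]{CMO23}. Our main result has no such restriction.

\begin{thm}[Theorem \ref{thm main}]\label{thm main intro}
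Let $G_n$ be split, and let $p$ be arbitrary. Let $\psi_0$ be basic, $\lambda=\lambda_{\psi_0}$ and $\OO'=d_{BV}(\OO^A_{\psi_0})$. Then
\[\Pi_{\psi_0}^{\mathrm{Weak}}=\bigcup_{\psi\in\Psi(G_n)_\lambda,\ d_{BV}(\OO_\psi^A)=\OO'}\Pi_\psi .\]
In particular, Conjecture \ref{conj weak} holds and $\Pi_{\psi_0}^{\mathrm{Weak}}$ consists of unitary representations.
\end{thm}

The two inclusions come from two theorems on wavefront sets. The first applies to all irreducible representations, unipotent or not.

\begin{thm}[Theorem \ref{thm upper}]\label{thm upper intro}
Let $G_n$ be quasi-split, and let $p$ be arbitrary. Every irreducible representation $\pi$ of $G_n$ satisfies
\[\WF(\pi)\le d_{BV}(\OO_{\phi_{\wh\pi}}).\]
Moreover, Conjecture \ref{conj Jiang}(i) holds for every local Arthur parameter of $G_n$.
\end{thm}

The displayed inequality was conjectured by Ciubotaru and Kim (\cite{CK24}) and by Hazeltine, Liu, Lo, and Shahidi (\cite{HLLS24}). The closest earlier result is that of Atobe and Ciubotaru (\cite[Theorem 1.4]{AC26}; see also \cite{LS26}). They assume that $G_n$ is split and $p>6n$ ($p>6n+3$ for $\SO_{2n+1}$). They prove Conjecture \ref{conj Jiang}(ii), and show that all other orbits occurring for $\Pi_\psi$ have smaller \emph{dimension} than $d_{BV}(\OO^A_\psi)$. For the closure ordering they need an additional hypothesis on twisted transfer. Theorem \ref{thm upper intro} needs none of these three assumptions. Combined with their theorem, it gives the whole of Conjecture \ref{conj Jiang} in their range of $p$.

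The second theorem extends \cite[Theorem 1.4.1]{CMO23} to all $p$ for split classical groups. Its proof does not use the case of large $p$. We call $\pi$ \emph{real unipotent} if $\lambda_{\phi_\pi}$ is a sum of characters $|\cdot|^x$ with $x\in\R$.

\begin{thm}[Theorem \ref{thm formula}]\label{thm formula intro}
Let $G_n$ be split, and let $p$ be arbitrary. If $\pi$ is real unipotent, then $\WF(\pi)=\{d_{BV}(\OO_{\phi_{\wh\pi}})\}$.
\end{thm}

The key step is the next proposition, which holds for any connected reductive group $G$ over $F$. A cocharacter $z$ of $G$ defines a grading $\fg=\bigoplus\fg_i$ of the Lie algebra and a parabolic subgroup $P$ with Lie algebra $\bigoplus_{i\ge0}\fg_i$. We write $\fg_i^\xi$ for the centralizer of $\xi$ in $\fg_i$.

\begin{prop}[Proposition \ref{prop inequality}]\label{prop key intro}
Let $\Pi$ be a unitary representation of $G$ of finite length. Let $\sigma$ be an irreducible constituent of its normalized Jacquet module along $P$, whose central character satisfies $|\omega_\sigma(z(t))|=|t|^{-e}$. If $\xi\in\fg_0$ lies in a maximal orbit of the local character expansion of $\sigma$, then
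\[2e\le\sum_{i>0}i\dim\fg_i^\xi .\]
\end{prop}

To deduce Theorem \ref{thm upper intro}, we place an anti-tempered representation in the Jacquet module of an anti-tempered representation of a larger group. The latter is unitary by Arthur's theory, and the resulting inequalities are exactly those defining $d_{BV}$. Theorem \ref{thm formula intro} comes from studying when equality holds.

Several of the ideas have earlier sources. The test vectors in \S\ref{sec exponents} are a variant of those of M{\oe}glin and Waldspurger (\cite{MW87}). Reading exponents and metaplectic constraints from the centralizer of a maximal orbit is an idea of M{\oe}glin (\cite{Moe96}; see also \cite{JLS16}), and Proposition \ref{prop equality} is a version of it. Enlarging Jordan blocks and returning by Jacquet modules is the device behind her construction of Arthur packets. The reduction of the upper bound to anti-tempered representations appears in \cite{CK24,HLLS24}. Proposition \ref{prop key intro} is in the spirit of Howe's theory of rank (\cite{How82}) and, for $\GL_N$, of \cite{Ber84,DGM25}. Finally, the passage from Theorems \ref{thm upper intro} and \ref{thm formula intro} to Theorem \ref{thm main intro} is the argument of \cite{LL23}.

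We do not treat exceptional groups or non-quasi-split forms. For small $p$ we obtain Conjecture \ref{conj Jiang}(ii) only for parameters trivial on $W_F$.

The paper is organized as follows. In \S\ref{sec prelim}, we fix notation and state the results that we quote. In \S\ref{sec exponents}, we prove Proposition \ref{prop key intro} and study the case of equality. Theorem \ref{thm upper intro} is proved in \S\ref{sec upper}, and Theorems \ref{thm formula intro} and \ref{thm main intro} in \S\ref{sec unipotent}. In \S\ref{sec general}, we discuss non-basic parameters and give an example.

\section{Preliminaries}\label{sec prelim}

\subsection{Partitions and rational nilpotent orbits}\label{sec orbits}
The group $G_n$ is the special isometry group of a nondegenerate $\epsilon$-symmetric space $V$, where $\epsilon=-1$ in the symplectic case and $\epsilon=1$ otherwise. Its Lie algebra is $\fg_n\subset\mathrm{End}(V)$. We call an integer $j\ge0$ \emph{symplectic} if $(-1)^j=\epsilon$, and \emph{orthogonal} otherwise.

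Partitions $\up=[p_1\ge p_2\ge\cdots]$ are padded with zeros. We write $l(\up)$ for the number of positive parts, $\up^*$ for the transpose, $\sqcup$ for the union, and $|\up|_j=p_1+\dots+p_j$. For a partition $\mu$ of $\dim V$, put $\kappa_j(\mu)=|\mu^*|_j$. This is a concave function of $j\geq 0$, and $\mu\le\mu'$ if and only if $\kappa_j(\mu)\ge\kappa_j(\mu')$ for all $j$. The \emph{type} of a nilpotent $X$ is the partition $\mu$ formed by its Jordan blocks, and $\kappa_j(X):=\dim\ker X^j=\kappa_j(\mu)$.

Let $U_j=F^j$ carry a regular nilpotent $e_j$ and a nondegenerate $(-1)^{j-1}$-symmetric form for which $e_j$ is skew-adjoint. We normalize the forms so that
\begin{equation}\label{eq blocks}
(\ker e_{j+2})^\perp/\ker e_{j+2}\cong (U_j,e_j).
\end{equation}
Every nilpotent $X\in\fg_n$ gives an orthogonal decomposition
\[(V,X)\cong\bigoplus_{j\ge1}\big(U_j\otimes V_j(X),\ e_j\otimes1\big).\]
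The space $V_j(X)$ is symplectic for symplectic $j$ and quadratic for orthogonal $j$. Its isometry class is determined by $X$, and
\begin{equation}\label{eq mult}
\dim V_j(X)=2\kappa_j(X)-\kappa_{j-1}(X)-\kappa_{j+1}(X).
\end{equation}
Hence $\mu$ is the type of an element of $\fg_n(\overline F)$ if and only if $\dim V-\kappa_j(\mu)$ is even for all orthogonal $j$. We then call $\mu$ a \emph{Jordan type}, and we identify geometric orbits with Jordan types.

\subsection{Barbasch-Vogan duality}
Let $\up$ be the partition of a nilpotent orbit of the dual Lie algebra. Then $d_{BV}(\up)$ is the largest Jordan type dominated by $(\up^*)^-$, $(\up^*)^+$ or $\up^*$, for $\Sp_{2n}$, $\SO_{2n+1}$ or $\SO_{2n}$ respectively. Here ${}^-$ lowers the last positive part by one and ${}^+$ raises the first part by one (\cite{BV85,Ach03}). The map $d_{BV}$ reverses the order. We need to express it through the numbers $\kappa_j$.

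Call an integer $a\ge0$ \emph{good} if it is odd (for $\Sp_{2n}$ and $\SO_{2n}$) or even (for $\SO_{2n+1}$), and \emph{bad} otherwise. Positive bad parts of $\up$ have even multiplicity. Call $j\ge0$ a \emph{break} of $\up$ if $j=0$ or $p_j>p_{j+1}$, and let $j^\flat$ be the largest break not exceeding $j$. Define
\[
s_j(\up)=|\up|_j+\tfrac{1+\epsilon}{2},\qquad
\theta_j(\up)=\begin{cases}1&\text{if $j^\flat$ is symplectic, and $j=j^\flat$ or $p_j$ is bad,}\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem BV}
\begin{enumerate}
\item[(a)] A Jordan type $\mu$ satisfies $\mu\le d_{BV}(\up)$ if and only if $\kappa_j(\mu)\ge s_j(\up)-1$ for every break $j\ge1$ of $\up$.
\item[(b)] We have $\kappa_j(d_{BV}(\up))=s_j(\up)-\theta_j(\up)$ for all $j\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $s_j$ is linear between breaks and constant after the last one, while $\kappa_j$ is concave and non-decreasing. So the inequalities at the breaks are equivalent to the same inequalities for all $j$. For $\SO_{2n}$, these say precisely that $\mu\le\up^*$. For $\SO_{2n+1}$, the relation $\mu\le(\up^*)^+$ requires in addition that $\kappa_{l(\up)+1}=2n+1$, and this follows from $\kappa_{l(\up)}\ge2n$. For $\Sp_{2n}$, let $r$ be the multiplicity of $p_1$. The relation $\mu\le(\up^*)^-$ requires in addition that $\kappa_j\ge jp_1$ for $j<r$. This follows from $\kappa_j\ge\frac jr\kappa_r>jp_1-1$.

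(b) Put $D_j=s_j-\theta_j$. Then $D_0=0$, and $D_j=\dim V$ for large $j$. For $j\ge1$,
\[2D_j-D_{j-1}-D_{j+1}=p_j-p_{j+1}+\theta_{j-1}+\theta_{j+1}-2\theta_j .\]
We claim that this is non-negative. We may assume $\theta_j=1$. If $j$ is not a break, then $\theta_{j-1}=\theta_{j+1}=1$. If $p_j-p_{j+1}=1$, then one of $p_j,p_{j+1}$ is bad, so one of $\theta_{j\pm1}$ is $1$. The case $p_j-p_{j+1}\ge2$ is clear.

For orthogonal $j$, the integer $\dim V-s_j$ has the parity of $\#\{i\le j\mid p_i\text{ is bad}\}$, which is the parity of $\theta_j$. Thus $D_j=\kappa_j(\mu_0)$ for a Jordan type $\mu_0$, and $\mu_0\le d_{BV}(\up)$ by (a).

Conversely, let $\mu=d_{BV}(\up)$, so that $\kappa_j(\mu)\ge s_j-1$ for all $j$. Suppose $\theta_j=0$. If $j$ is orthogonal, parity gives $\kappa_j(\mu)\ge s_j$. If $j$ is symplectic, then $j$ is not a break and $\theta_{j\pm1}=0$, so concavity gives $\kappa_j(\mu)\ge\frac12(s_{j-1}+s_{j+1})=s_j$. Hence $\mu\le\mu_0$.
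\end{proof}

We call $k\ge1$ \emph{critical} for $\up$ if $k$ is symplectic, $k-1$ is a break, and $p_k$ is bad. In that case $p_k=p_{k+1}>0$. The next lemma is a small part of the known description of the fibers of $d_{BV}$ (see \cite[\S3.1]{LL23}).

\begin{lemma}\label{lem critical}
If $\up'>\up$ and $d_{BV}(\up')=d_{BV}(\up)$, then some critical index of $\up$ is a break of $\up'$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem BV}(b), $|\up'|_j-|\up|_j=\theta_j(\up')-\theta_j(\up)\in\{0,1\}$. Let $k$ be the first index where this equals $1$. Then $p'_i=p_i$ for $i<k$, $p'_k=p_k+1$, and $p'_{k+1}\le p_{k+1}$. So $k-1$ is a break of $\up$ and $k$ is a break of $\up'$. Since $\theta_k(\up')=1$, the index $k$ is symplectic. The part $p_k+1$ occurs once more in $\up'$ than in $\up$. It is therefore good, and $p_k$ is bad.
\end{proof}

\subsection{Parameters and Jacquet modules}\label{sec par}
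We write $\nu=|\det|$, $\one_a$ for the trivial representation of $\GL_a(F)$, and $S_a$ for the $a$-dimensional irreducible representation of $\SL_2(\BC)$. A unitary supercuspidal representation $\rho$ of $\GL_d(F)$ is identified with its parameter, and $\delta(\rho,a)$ is the discrete series with parameter $\rho\otimes S_a$. Normalized induction is written $\times$ and $\rtimes$. The notation $\tau_1\otimes\dots\otimes\tau_k\otimes\pi'\le r(\pi)$ means that the left side is an irreducible constituent of the corresponding normalized Jacquet module. Let $\up(\phi)$ be the partition of $\OO_\phi$, and put $\up(\sigma)=\up(\phi_\sigma)$ and $\lambda_\sigma=\lambda_{\phi_\sigma}$.

We quote the following results. None of them restricts $p$.

\begin{enumerate}
\item[(R1)] (\cite{Zel80}, \cite{Tad95}, \cite[\S15]{MT02}.) An irreducible representation of $\GL_k(F)$ is generic if and only if some Jacquet module of it contains a term $\rho_1\nu^{y_1}\otimes\dots\otimes\rho_r\nu^{y_r}$ with $y_1\ge\dots\ge y_r$. The constituents of the Jacquet modules of $\zeta\rtimes\pi$ for the Levi subgroups $\GL_k(F)\times G_{n-k}$ are those of the representations
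\[(\zeta_1\times\zeta_3^\vee\times\tau)\otimes(\zeta_2\rtimes\pi'),\qquad \zeta_1\otimes\zeta_2\otimes\zeta_3\le r(\zeta),\quad \tau\otimes\pi'\le r(\pi).\]

\item[(R2)] (\cite{Art13}.) Each irreducible $\sigma$ is the quotient of a standard module $\delta_1\nu^{t_1}\times\dots\times\delta_r\nu^{t_r}\rtimes\sigma_t$ with $\sigma_t$ tempered. Each tempered representation is a summand of some $\delta_1\times\dots\times\delta_r\rtimes\sigma_0$ with $\sigma_0$ in the discrete series. In both cases, the $L$-parameter is the sum of that of the classical factor, those of the $\GL$-factors, and their duals. If $\sigma_t$ is tempered and real unipotent, then $\delta(1,a)\rtimes\sigma_t$ is irreducible whenever $a$ is bad or is a part of $\up(\sigma_t)$.

\item[(R3)] (M{\oe}glin; see \cite{Xu17}.) If $\tau\otimes\pi'\le r(\pi)$, then $\lambda_\pi=\lambda_\tau\oplus\lambda_{\pi'}\oplus\lambda_\tau^\vee$. So $\lambda_\pi$ depends only on the cuspidal support of $\pi$.

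\item[(R4)] (\cite[\S7, especially Lemma 7.3]{Xu17}.) Let $\phi$ be a discrete parameter, that is, a multiplicity-free sum of representations $\rho\otimes S_a$ that are self-dual of the same type as the dual group. If $\sigma\in\Pi_\phi$ and $\rho\nu^x\otimes\sigma'\le r(\sigma)$, then $x>0$, $\rho\otimes S_{2x+1}\subset\phi$, and $\sigma'\in\Pi_{\phi_-}$. Here $\phi_-$ is obtained by replacing $\rho\otimes S_{2x+1}$ with $\rho\otimes S_{2x-1}$. If $x\ge1$, $\rho\otimes S_{2x+1}\subset\phi$ and $\rho\otimes S_{2x-1}\not\subset\phi$, then this relation between $\sigma$ and $\sigma'$ is a bijection from $\Pi_\phi$ to $\Pi_{\phi_-}$.

\item[(R5)] We have $\Pi_{\phi_\psi}\subset\Pi_\psi$ (\cite{Art13}). Every $\sigma\in\Pi_\psi$ satisfies $\lambda_\sigma=\lambda_\psi$ and $\up(\sigma)\ge\up(\phi_\psi)$ (\cite{HLLZ22} for $\Sp_{2n}$ and $\SO_{2n+1}$, and \cite{HLL26} for even orthogonal groups).

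\item[(R6)] (\cite{Lus95,Sol25}.) If $\sigma$ is real unipotent and $\sigma'\ne\sigma$ is a constituent of its standard module, then $\up(\sigma')>\up(\sigma)$.

\item[(R7)] (\cite[\S2.3 and Proposition 1.6]{LL23}.) Let $G_n$ be split, let $\phi^0$ be tempered, and suppose $\lambda_\phi=\lambda_{\phi^0}$. Then $\up(\phi)\le\up(\phi^0)$. If also $d_{BV}(\up(\phi))=d_{BV}(\up(\phi^0))$, then $\phi=\phi_\psi$ for some local Arthur parameter $\psi$.
\end{enumerate}

Statement (R6) is the triangularity in the $p$-adic Kazhdan--Lusztig multiplicity formula: in the Vogan variety, the orbit of $\phi_\sigma$ lies in the boundary of that of $\phi_{\sigma'}$. This gives a strict inequality of partitions (\cite[\S3.3]{CO26}). For classical groups, \cite{Sol25} uses the correspondence of \cite{AMS22}, whose $L$-parameters are Arthur's. Indeed, the two correspondences agree on supercuspidal representations, hence on infinitesimal parameters. Both respect temperedness and the Langlands classification, and a tempered parameter is determined by its infinitesimal parameter. Theorem \ref{thm upper intro} does not use (R6) or (R7).

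\subsection{Aubert-Zelevinsky involution}\label{sec AZ}
The involution preserves cuspidal support and commutes with induction in the Grothendieck group. If $\rho\nu^x\otimes\sigma'\le r(\sigma)$, then $\rho^\vee\nu^{-x}\otimes\wh{\sigma'}\le r(\wh\sigma)$ (\cite{Aub95}). Let $\wh\psi$ be obtained from $\psi$ by exchanging the two copies of $\SL_2(\BC)$, so that $\OO_{\phi_{\wh\psi}}=\OO_\psi^A$. By \cite[\S7.1]{Art13} and \cite[Lemma 4.4.4]{AGIKMS},
\begin{equation}\label{eq AZ}
\Pi_{\wh\psi}=\{\wh\pi\mid\pi\in\Pi_\psi\}.
\end{equation}
In particular, the dual of a discrete series of $G_n$ is unitary. The dual $Z(\rho,a)$ of $\delta(\rho,a)$ is also unitary (\cite{Tad86}). Its cuspidal Jacquet module is $\rho\nu^{-(a-1)/2}\otimes\dots\otimes\rho\nu^{(a-1)/2}$, and $Z(1,a)=\one_a$.

\begin{defn}
An \emph{anti-tempered module} is a representation
\begin{equation}\label{eq J}
J=Z(\rho_1,a_1)\times\dots\times Z(\rho_r,a_r)\rtimes\wh{\sigma_0}
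\end{equation}
with $\sigma_0$ in the discrete series. Its partition is $\up_J=\up(\sigma_0)\sqcup\bigsqcup_i[a_i^{2\dim\rho_i}]$.
\end{defn}

Such a $J$ is unitary of finite length. By (R2), if $\wh\pi$ is tempered, then $\pi$ is a summand of some $J$ with $\up_J=\up(\wh\pi)$. We call $J$ real unipotent if its constituents are.

\section{Exponents of unitary representations}\label{sec exponents}

In this section, $G$ is the group of $F$-points of any connected reductive group, with Lie algebra $\fg$. Representations are smooth and of finite length. Fix a nondegenerate invariant symmetric form $B$ on $\fg$, a nontrivial character $\psi_F$ of $F$, and a uniformizer $\varpi$ of the ring of integers $\mathfrak o$.

\subsection{Wavefront cones}
Let $\CC(\Pi)\subset\fg$ be the $p$-adic closure of the union of the orbits $\OO$ with $c_\OO(\Pi)\neq0$. An element $\xi\in\CC(\Pi)$ is \emph{maximal} if its orbit is open in $\CC(\Pi)$. The coefficient of that orbit is then nonzero, and maximal elements are dense in $\CC(\Pi)$. An irreducible representation $\tau$ of $\GL_k(F)$ is generic if and only if $e_k\in\CC(\tau)$ (\cite{MW87}, and \cite{Var14} for $p=2$).

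Fix $\xi\in\fg$. The alternating form $\beta(Y,Z)=B(\xi,[Y,Z])$ has radical $\fg^\xi$, and we put $\BW=\fg/\fg^\xi$. Call an $\mathfrak o$-lattice $L\subset\fg$ \emph{small} if $\psi_F(\frac12\beta(L,L))=1$. For $Y,Z$ in a fixed compact set and $m\to\infty$, the Campbell--Hausdorff formula gives
\[\exp(\varpi^mY)\exp(\varpi^mZ)=\exp(\varpi^m(Y+Z))\exp\big(\tfrac12\varpi^{2m}[Y,Z]+O(\varpi^{3m})\big).\]
Its denominators are absorbed by taking $m$ large, so nothing is required of $p$. If $L$ is small and $m$ is large, then $K_m=\exp(\varpi^mL)$ is a compact open subgroup, and
\[\chi_m(\exp\varpi^mY)=\psi_F(\varpi^{-m}B(\xi,Y))\]
is a character of $K_m$. Let $\Pi_m(L)$ be the $\chi_m$-eigenspace in $\Pi$, and $\mathsf P_m$ the projection onto it. Thus $\Pi_m(L)$ is the space of vectors fixed by the operators
\[H_m(Y)=\psi_F(-\varpi^{-m}B(\xi,Y))\,\Pi(\exp\varpi^mY)\]
for $Y\in L$. Given a compact set $C\subset\fg$, the same formula shows that for large $m$,
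\begin{equation}\label{eq Heis}
H_m(Y)H_m(Z)v=\psi_F(\tfrac12\beta(Y,Z))H_m(Y+Z)v\qquad(Y,Z\in C,\ v\in\Pi_m(L)).
\end{equation}

\begin{lemma}\label{lem test}
Let $L$ be small.
\begin{enumerate}
\item[(a)] If $\xi\notin\CC(\Pi)$, then $\Pi_m(L)=0$ for large $m$.
\item[(b)] If $\xi$ is maximal in $\CC(\Pi)$, then for large $m$ the dimension of $\Pi_m(L)$ is a nonzero constant, which depends on $L$ only through $L+\fg^\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L^*$ be the lattice dual to $L$ under $\psi_F\circ B$. Apply the local character expansion to the idempotent defining $\mathsf P_m$, and use the homogeneity of the orbital measures $\mu_\OO$. For large $m$ we obtain
\[\dim\Pi_m(L)=\sum_\OO c_\OO\,\mu_\OO(\varpi^{-2m}\xi+\varpi^{-m}L^*)=\sum_\OO c_\OO\,|\varpi|^{-m\dim\OO}\mu_\OO(\xi+\varpi^mL^*).\]
For large $m$, only orbits whose closure contains $\xi$ contribute. This proves (a). In (b), only the orbit $\OO$ of $\xi$ contributes. It is an analytic submanifold with tangent space $[\fg,\xi]$ at $\xi$, and $\mu_\OO$ has a smooth nonvanishing density. So the sum is eventually $c_\OO\,\mathrm{vol}(L^*\cap[\fg,\xi])$. Finally, $L^*\cap[\fg,\xi]$ is the annihilator of $L+\fg^\xi$.
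\end{proof}

Let $z:\mathbb G_m\to G$ be a cocharacter over $F$, with weight spaces $\fg_i$. Let $P=MN$ be the parabolic subgroup with $\fm=\fg_0$ and $\fn=\bigoplus_{i>0}\fg_i$, and let $r_P$ be the normalized Jacquet functor. A lattice is \emph{graded} if $L=\bigoplus L_i$ with $L_i\subset\fg_i$. The next lemma is the usual lemma of Jacquet and Casselman.

\begin{lemma}\label{lem Jacquet}
Let $\xi\in\fm$, let $L$ be small and graded, and let $m$ be large. Let $a=z(t)$ with $|t|<1$. Then the nonzero eigenvalues of $T_m=\mathsf P_m\Pi(a)$ on $\Pi_m(L)$ are the numbers $\delta_P^{1/2}(a)\omega_\sigma(a)$, where $\sigma$ runs over the irreducible constituents of $r_P(\Pi)$ with $\sigma_m(L_0)\ne0$.
\end{lemma}

\begin{proof}
There is an Iwahori decomposition $K_m=K^+K^0K^-$ with $K^+\subset N$ and $K^0\subset M$, and $\chi_m$ is trivial on $K^\pm$. Let $\mathsf P^+$ be the average over $K^+$. Then $T_m^r=\mathsf P^+\Pi(a^r)$ on $\Pi_m(L)$. So the natural map $\Pi_m(L)\to(\Pi_N)_m(L_0)$ intertwines $T_m$ with $a$, and its kernel is killed by a power of $T_m$.

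This map is onto. Indeed, lift a vector $\bar v$ of the target to a $(K^0,\chi_m)$-eigenvector $v$. For large $r$, the vector $\Pi(a^r)v$ is fixed by $K^-$. Then $\mathsf P^+\Pi(a^r)v$ lies in $\Pi_m(L)$ and maps to $a^r\bar v$. Since the target is finite dimensional and $a$ acts invertibly on it, surjectivity follows. The lemma now follows from the exactness of $\sigma\mapsto\sigma_m(L_0)$.
\end{proof}

\begin{cor}\label{cor cones}
\begin{enumerate}
\item[(a)] $\CC(\Pi)$ is the union of the cones of the constituents of $\Pi$.
\item[(b)] If $\sigma$ is a constituent of $r_P(\Pi)$, then $\CC(\sigma)\subset\CC(\Pi)$.
\item[(c)] For any representation $\sigma$ of $M$, we have $\CC(\sigma)+\fn\subset\CC(\Ind_P^G\sigma)$.
\end{enumerate}
\end{cor}

\begin{proof}
In (a), one inclusion is clear, and the other follows by applying Lemma \ref{lem test} to the maximal elements for a constituent. Part (b) follows in the same way, using Lemma \ref{lem Jacquet}. For (c), let $\xi\in X+\fn$ with $X$ maximal in $\CC(\sigma)$, and let $L$ be graded and small for $\xi$. On $K_m\cap P$, the character $\chi_m$ is inflated from the character of $K_m\cap M$ attached to $X$. So a nonzero vector of $\sigma_m(L_0)$ defines a nonzero $\chi_m$-eigenvector of $\Ind_P^G\sigma$ supported on $PK_m$. Now apply Lemma \ref{lem test} and take closures.
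\end{proof}

\subsection{The inequality}
For an irreducible representation $\sigma$ of $M$, define $\ex(\sigma)\in\R$ by $|\omega_\sigma(z(t))|=|t|^{-\ex(\sigma)}$. If $\xi\in\fm$, then $\BW$ is graded, and $\beta$ puts $\BW_i$ and $\BW_{-i}$ in duality. Put $h=\sum_{i>0}i\dim\BW_i$. For $a=z(t)$ we have
\begin{equation}\label{eq modulus}
|\delta_P^{1/2}(a)\omega_\sigma(a)|=|t|^{h/2}\cdot|t|^{\frac12\sum_{i>0}i\dim\fg_i^\xi-\ex(\sigma)} .
\end{equation}

\begin{prop}\label{prop inequality}
Let $\Pi$ be unitary, $\sigma$ an irreducible constituent of $r_P(\Pi)$, and $\xi$ a maximal element of $\CC(\sigma)$. Then
\begin{equation}\label{eq key}
2\ex(\sigma)\le\sum_{i>0}i\dim\fg_i^\xi .
\end{equation}
\end{prop}

\begin{proof}
Fix a small graded lattice $L$, and let $L^\perp=\{Z\in\fg\mid\psi_F(\beta(L,Z))=1\}$. Fix $a=z(t)$ with $|t|<1$. Since $a$ fixes $\xi$, the lattice $L'=\Ad(a)L$ is small, and $\Pi(a)$ maps $\Pi_m(L)$ isometrically onto $\Pi_m(L')$. Put $I=[L':L'\cap L^\perp]$. The quotient $L^\perp/\fg^\xi$ is a lattice in $\BW$, and $L'$ contains $\bigoplus_{i>0}t^{-i}L_{-i}$. Hence
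\[I\ge c\,|t|^{-h}\]
for a constant $c>0$ independent of $t$.

Now take $m$ large, depending on $t$. Let $w\in\Pi_m(L)$ and $v\in\Pi_m(L')$ be unit vectors, and let $Z$ run over representatives of $L'/(L'\cap L^\perp)$. By \eqref{eq Heis}, for $Y\in L$ the unitary operator $H_m(Y)$ multiplies $H_m(Z)w$ by $\psi_F(\beta(Y,Z))$. These characters of $L$ are distinct, so the $I$ vectors $H_m(Z)w$ are orthonormal. Each $H_m(Z)$ fixes $v$, so $\langle v,H_m(Z)w\rangle=\langle v,w\rangle$. Bessel's inequality gives $I\,|\langle v,w\rangle|^2\le1$. Therefore $\|T_m\|\le I^{-1/2}$.

By Lemma \ref{lem test}(b) for $M$ and Lemma \ref{lem Jacquet}, the number $\delta_P^{1/2}(a)\omega_\sigma(a)$ is an eigenvalue of $T_m$. Thus
\[|\delta_P^{1/2}(a)\omega_\sigma(a)|\le c^{-1/2}|t|^{h/2}.\]
This inequality no longer involves $m$. Letting $t\to0$ in \eqref{eq modulus} gives \eqref{eq key}.
\end{proof}

\subsection{The case of equality}
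For a quadratic space $Q$ of even dimension, let $\chi_Q(t)$ be the Hilbert symbol $(t,(-1)^{\dim Q/2}\det Q)$. For the facts on Heisenberg groups and Weil representations used below, see \cite[Chapter 2]{MVW87} and \cite{Kud94}.

\begin{prop}\label{prop equality}
Let $\Pi$ be unitary, and let $\xi\in\fm$ be maximal in $\CC(\Pi)$.
\begin{enumerate}
\item[(a)] There is an irreducible constituent $\sigma$ of $r_P(\Pi)$ with $\xi\in\CC(\sigma)$ for which \eqref{eq key} is an equality.
\item[(b)] Suppose that $\fg_i=0$ for $i>2$, and that $z(t)=\iota(\mathrm{diag}(t,t^{-1}))$ for a homomorphism $\iota:\SL_2\to G$ centralizing $\xi$. Decompose the symplectic $\SL_2$-module $\BW$ as
\[\BW=\BW^{\SL_2}\oplus(F^2\otimes Q)\oplus(\Sym^2F^2\otimes R),\]
with $Q$ quadratic and $R$ symplectic. Then $\dim Q$ is even, and $\sigma$ can be chosen so that moreover $\omega_\sigma(z(t))=\chi_Q(t)|t|^{-\ex(\sigma)}$.
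\end{enumerate}
\end{prop}

\begin{proof}
We first let $m$ tend to infinity, so that \eqref{eq Heis} holds for all $Y,Z$. Fix a non-principal ultrafilter on the positive integers. Consider the bounded sequences $(v_m)$ in $\Pi$, with the inner product $\lim\langle v_m,w_m\rangle$ along the ultrafilter, modulo sequences of norm zero. For small $L$, let $\CV(L)$ be the subspace represented by sequences with $v_m\in\Pi_m(L)$ for large $m$. Its dimension is the eventual dimension of $\Pi_m(L)$, which is finite and nonzero by Lemma \ref{lem test}(b). Put $\CV=\bigcup_L\CV(L)$.

By \eqref{eq Heis}, the operators $H(Y)=(H_m(Y))_m$ for $Y\in\fg$ preserve $\CV$ and satisfy the Heisenberg relations there. The space of $H(L)$-fixed vectors is $\CV(L)$, and $(\mathsf P_m)_m$ is the average over $H(L)$. If $Y\in\fg^\xi$, then $L+\mathfrak oY$ is small, and Lemma \ref{lem test}(b) gives $\CV(L+\mathfrak oY)=\CV(L)$. So $\fg^\xi$ acts trivially, and $\CV$ is a smooth unitary representation of the Heisenberg group of $\BW$. By the Stone--von Neumann theorem,
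\[\CV=\CS\otimes E,\]
where $\CS$ is the irreducible representation with central character $\psi_F$, and $E\neq0$ is a finite dimensional Hilbert space. Each $g\in G$ fixing $\xi$ acts unitarily on $\CV$ through $\Pi(g)$, and conjugates $H(Y)$ to $H(\Ad(g)Y)$.

(a) Realize $\CS$ as $C_c^\infty(\BW_-,\CS_0)$, where $\BW_-=\bigoplus_{i<0}\BW_i$ and $\CS_0$ is the Heisenberg representation for $\BW_0$. Let $a=z(t)$ with $|t|<1$. The unitary operator
\[(A_tf)(y)=|t|^{h/2}f(\Ad(a)^{-1}y)\]
conjugates the Heisenberg group in the same way as $a$. By Schur's lemma, $a$ acts on $\CV$ as $A_t\otimes u_t$, with $u_t$ unitary.

Fix a small graded $L$. There are graded lattices $\Lambda'\subset\Lambda$ in $\BW_-$ such that $\CS^L$ is the space of functions $\Lambda/\Lambda'\to\CS_0^{L_0}$. The operator $T=(T_m)_m$ on $\CV(L)=\CS^L\otimes E$ is $T'\otimes u_t$, where $T'f=1_\Lambda\cdot A_tf$. Since $\Ad(a)^{-1}$ contracts $\BW_-$, we have $(T')^rf=|t|^{rh/2}f(0)1_\Lambda$ for large $r$. So the nonzero eigenvalues of $T$ are exactly the eigenvalues of $|t|^{h/2}u_t$.

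On the other hand, the characteristic polynomial of $T$ is the limit of those of the $T_m$. Let $\Sigma$ be the set of constituents $\sigma$ of $r_P(\Pi)$ for which $\{m\mid\sigma_m(L_0)\neq0\}$ belongs to the ultrafilter. By Lemma \ref{lem Jacquet}, the nonzero eigenvalues of $T$ are the numbers $\delta_P^{1/2}(a)\omega_\sigma(a)$ with $\sigma\in\Sigma$. Thus $\Sigma$ is nonempty. Each $\sigma\in\Sigma$ has $\xi\in\CC(\sigma)$ by Lemma \ref{lem test}(a), and gives equality in \eqref{eq key} by \eqref{eq modulus}.

(b) The metaplectic double cover $\Mp_2(F)$ acts on $\CS$ by the tensor product $\Omega$ of the Weil representations of the three summands. By Schur's lemma, the action of $\SL_2(F)$ on $\CV$ is $\Omega\otimes u$ for a homomorphism $u:\Mp_2(F)\to\mathrm U(E)$, which is not assumed to be continuous.

We claim that $u$ is trivial. Let $n(x)$, $x\in F$, be the canonical lift of the upper unipotent subgroup. As $n(x)$ is conjugate to $n(4x)=n(x)^4$, taking fourth powers permutes the eigenvalues of $u(n(x))$. So $u(n(x))^b=1$ for all $x$, where $b=4^{(\dim E)!}-1$. Hence $u(n(x))=u(n(x/b))^b=1$. The conjugates of the $n(x)$ generate $\Mp_2(F)$, which proves the claim.

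The third summand has an $\SL_2$-stable polarization, coming from a polarization of $R$. On that factor of $\Omega$, the group $\SL_2(F)$ therefore acts by linear substitutions. The second factor is the usual Weil representation on $C_c^\infty(Q)$. By the claim it descends to $\SL_2(F)$, so $\dim Q$ is even. The diagonal torus then acts on $C_c^\infty(Q)$ by unitary dilations multiplied by $\chi_Q$. Thus $u_t=\chi_Q(t)$, and each $\sigma\in\Sigma$ satisfies $\delta_P^{1/2}(a)\omega_\sigma(a)=\chi_Q(t)|t|^{h/2}$ for $|t|<1$. Such $t$ generate $F^\times$, and (b) follows.
\end{proof}

\section{The upper bound}\label{sec upper}

We return to the classical groups. Let $z$ be the cocharacter that acts by $t$ on an isotropic subspace $F^k$, by $t^{-1}$ on a dual isotropic subspace, and trivially on their orthogonal complement $V'$. Then $M$ is the product of $\GL_k(F)$ and the classical group of $V'$. We write $\ex(\tau)$ for $\ex(\tau\otimes\pi')$.

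Let $\xi=(e_k,X)\in\fm$ with $X$ nilpotent. The centralizer of $\xi$ in $\fg_1=\mathrm{Hom}(V',F^k)$ has dimension $\kappa_k(X)$. The space $\fg_2$ is $\Sym^2F^k$ or $\bigwedge^2F^k$, for $\epsilon=-1$ or $1$. On it, $e_k$ has $\lceil k/2\rceil$ or $\lfloor k/2\rfloor$ Jordan blocks respectively. Put $\epsilon_k=\epsilon$ for odd $k$ and $\epsilon_k=0$ for even $k$. Then
\begin{equation}\label{eq centralizer}
\sum_{i>0}i\dim\fg_i^\xi=\kappa_k(X)+k-\epsilon_k .
\end{equation}
We also note that
\begin{equation}\label{eq eps}
|\up|_k+\epsilon_k=\begin{cases}s_k(\up)-1&\text{if $k$ is symplectic,}\\ s_k(\up)&\text{if $k$ is orthogonal.}\end{cases}
\end{equation}

\begin{lemma}\label{lem raise}
Let $J$ be an anti-tempered module of $G_n$, and let $k\ge1$ be a break of $\up=\up_J$. There are an anti-tempered module $J^+$ of $G_{n+k}$ with partition
\[\up_{J^+}=[p_1+2,\dots,p_k+2,p_{k+1},\dots]\]
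and an irreducible generic representation $\tau$ of $\GL_k(F)$ with $2\ex(\tau)=|\up|_k+k$, such that $\tau\otimes\pi\le r(J^+)$ for every constituent $\pi$ of $J$. If $J$ is real unipotent, then so is $J^+$.
\end{lemma}

\begin{proof}
Write $J$ as in \eqref{eq J}. Let $\rho'_i\otimes S_{b_i}$, $1\le i\le j$, be the summands of $\phi_{\sigma_0}$ with $b_i\ge p_k$, ordered so that $b_1\ge\dots\ge b_j$. Replace $b_1,\dots,b_j$ by $b_1+2,\dots,b_j+2$, one at a time and in this order. Every intermediate parameter is multiplicity free and has the same determinant. Put $y_i=(b_i+1)/2$. By (R4) and \S\ref{sec AZ}, the final packet contains a discrete series $\sigma_0^+$ with
\[\rho'_j\nu^{-y_j}\otimes\dots\otimes\rho'_1\nu^{-y_1}\otimes\wh{\sigma_0}\le r(\wh{\sigma_0^+}).\]
The exponents are non-increasing. By (R1), $\tau_0\otimes\wh{\sigma_0}\le r(\wh{\sigma_0^+})$ for a generic $\tau_0$ with this cuspidal support.

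Define $J^+$ by replacing $\sigma_0$ with $\sigma_0^+$, and each $a_i\ge p_k$ with $a_i+2$. For these $i$, put $x_i=(a_i+1)/2$. Then $\rho_i\nu^{-x_i}\otimes Z(\rho_i,a_i)\otimes\rho_i\nu^{x_i}\le r(Z(\rho_i,a_i+2))$. By (R1), the Jacquet module of $J^+$ contains all constituents of
\[\Big(\prod_{a_i\ge p_k}(\rho_i\nu^{-x_i}\times\rho_i^\vee\nu^{-x_i})\times\tau_0\Big)\otimes J .\]
Let $\tau$ be the generic constituent of the first factor. Then $\ex(\tau)=\sum_{i\le k}(p_i+1)/2$.
\end{proof}

\begin{thm}\label{thm upper}
Let $G_n$ be quasi-split.
\begin{enumerate}
\item[(a)] For every anti-tempered module $J$, all elements of $\CC(J)$ have type at most $d_{BV}(\up_J)$.
\item[(b)] For every irreducible $\pi$, we have $\CC(\pi)\subset\CC(J)$ for an anti-tempered module $J$ with $\up_J=\up(\wh\pi)$, which is real unipotent if $\pi$ is. Hence $\WF(\pi)\le d_{BV}(\OO_{\phi_{\wh\pi}})$.
\item[(c)] For every $\psi$ and every $\pi\in\Pi_\psi$, we have $\WF(\pi)\le d_{BV}(\OO^A_\psi)$.
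\end{enumerate}
\end{thm}

\begin{proof}
(a) It suffices to consider a maximal element $X$ of $\CC(\pi)$, for a constituent $\pi$ of $J$. Let $k\ge1$ be a break of $\up=\up_J$, and take $J^+$ and $\tau$ from Lemma \ref{lem raise}. As $\tau$ is generic, $(e_k,X)$ is maximal in $\CC(\tau\otimes\pi)$. As $J^+$ is unitary, Proposition \ref{prop inequality} and \eqref{eq centralizer} give
\[|\up|_k+k\le\kappa_k(X)+k-\epsilon_k .\]
By \eqref{eq eps}, $\kappa_k(X)\ge s_k(\up)-1$. Now apply Lemma \ref{lem BV}(a).

(b) By (R2) for $\wh\pi$, the representation $\pi$ is a constituent of some
\[Z(\rho_1,a_1)\nu^{t_1}\times\dots\times Z(\rho_r,a_r)\nu^{t_r}\rtimes\wh{\sigma_0},\]
where setting all $t_i=0$ gives a module $J$ with $\up_J=\up(\wh\pi)$. The restriction to a special maximal compact subgroup does not depend on the $t_i$, so neither does the character near the identity. Corollary \ref{cor cones}(a) gives $\CC(\pi)\subset\CC(J)$.

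(c) By \eqref{eq AZ} and (R5), $\OO_{\phi_{\wh\pi}}\ge\OO_{\phi_{\wh\psi}}=\OO_\psi^A$. Since $d_{BV}$ reverses the order, (c) follows from (b).
\end{proof}

\section{Unipotent representations with real infinitesimal parameter}\label{sec unipotent}

In this section $G_n$ is split. We show that the upper bound is attained by every real unipotent representation, and then prove Conjecture \ref{conj weak}.

\begin{thm}\label{thm formula}
If $\pi$ is real unipotent, then $\CC(\pi)$ contains an element of type $d_{BV}(\up(\wh\pi))$. Hence $\WF(\pi)=\{d_{BV}(\OO_{\phi_{\wh\pi}})\}$.
\end{thm}

The proof is by induction on $n$, the case $n=0$ being trivial. Until it is completed in \S\ref{sec end}, we assume the theorem in ranks smaller than $n$.

\subsection{Anti-tempered representations with good parts}

\begin{lemma}\label{lem exponents}
Let $J$ be a real unipotent anti-tempered module, and $\up=\up_J$. Suppose that $\tau\otimes\pi'\le r(J)$, with $\tau$ a generic representation of $\GL_k(F)$. Then $k\le l(\up)$, the central character of $\tau$ takes positive values, and $2\ex(\tau)\le|\up|_k-k$.
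\end{lemma}

\begin{proof}
By (R1) and (R3), we have $\nu^{-y_1}\otimes\dots\otimes\nu^{-y_k}\otimes\pi'\le r(J)$, where the $\nu^{-y_i}$ form the cuspidal support of $\tau$ and $y_1\le\dots\le y_k$ are real. It suffices to show that for any such sequence, the numbers $2y_i+1$ form a sub-multiset of the positive parts of $\up$. We prove this by induction on the rank.

By (R1), the sequence $(-y_i)$ is a shuffle of a sequence coming from $\wh{\sigma_0}$ and, for each factor $\one_a$ of $J$, two initial segments of $(-\frac{a-1}2,-\frac{a-3}{2},\dots,\frac{a-1}2)$. Since $(-y_i)$ is non-increasing, these segments have length at most one. We may therefore assume $J=\wh{\sigma_0}$.

Choose an irreducible $\pi_1$ with $\nu^{-y_1}\otimes\pi_1\le r(J)$ whose Jacquet module contains the rest of the sequence. By (R4), $2y_1+1$ is a positive part of $\up$, and $\wh{\pi_1}$ is tempered, with the partition obtained by changing this part to $2y_1-1$. The induction hypothesis applies to $\pi_1$. The new part is not among the $2y_i+1$, because $y_i\ge y_1$. This completes the induction.
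\end{proof}

\begin{lemma}\label{lem isotropic}
Suppose that $\wh\pi$ is tempered and real unipotent, and that all positive parts of $\up=\up(\wh\pi)$ are good. Put $D_j=\kappa_j(d_{BV}(\up))$. Let $X$ be a maximal element of $\CC(\pi)$ whose type is not $d_{BV}(\up)$. Then there is an orthogonal $j$ with $1\le j<l(\up)$ such that $V_j(X)$ is anisotropic and
\[\kappa_j(X)\ge D_j+2,\qquad 2D_j-D_{j-1}-D_{j+1}<\dim V_j(X)\le4 .\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm upper}, the difference $\kappa_j(X)-D_j$ is non-negative. It vanishes for $j=0$ and for large $j$, but not identically. Let $j$ be the largest index where it attains its maximum. By \eqref{eq mult},
\[\dim V_j(X)>2D_j-D_{j-1}-D_{j+1}\ge0 .\]

Suppose that $V_j(X)$ has a nonzero isotropic vector. Splitting off a hyperbolic plane, we can write $X=(e_j,X')$ in the Lie algebra of a Levi subgroup $\GL_j(F)\times G_{n-j}$. Then $\kappa_j(X)=\kappa_j(X')+2j$. Since $\pi$ is unitary, Proposition \ref{prop equality}(a) and \eqref{eq centralizer} give $\tau\otimes\pi'\le r(\pi)$ with $e_j\in\CC(\tau)$ and $2\ex(\tau)=\kappa_j(X)-j-\epsilon_j$. So $\tau$ is generic, and Lemma \ref{lem exponents} gives $j\le l(\up)$ and $\kappa_j(X)\le|\up|_j+\epsilon_j$. As $p_j$ is good, $\theta_j(\up)=0$ if $j$ is orthogonal. Hence $|\up|_j+\epsilon_j\le D_j$ by \eqref{eq eps}, which contradicts the choice of $j$.

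Thus $V_j(X)$ is nonzero and anisotropic. So $j$ is orthogonal and $\dim V_j(X)\le4$. Both $\dim V-\kappa_j(X)$ and $\dim V-D_j$ are even, so $\kappa_j(X)\ge D_j+2$. Finally $j<l(\up)$, because $D_i\ge\dim V-1$ for $i\ge l(\up)$.
\end{proof}

\begin{prop}\label{prop good}
Theorem \ref{thm formula} holds if $\wh\pi$ is tempered and all positive parts of $\up=\up(\wh\pi)$ are good, with multiplicity at most two.
\end{prop}

\begin{proof}
Keep the notation $D_j$, and write $s_j=s_j(\up)$. Suppose first that the positive parts are distinct. For orthogonal $j$ with $1\le j<l(\up)$, the indices $j\pm1$ are symplectic breaks. Therefore
\[2D_j-D_{j-1}-D_{j+1}=p_j-p_{j+1}+2\ge4 .\]
By Lemma \ref{lem isotropic}, every maximal element of $\CC(\pi)$ has type $d_{BV}(\up)$.

Otherwise, let $a=p_k=p_{k+1}$ be the largest repeated part, and put $x_i=(p_i-1)/2$. The representation $\pi$ is a summand of $\one_a\times\one_{a_2}\times\dots\times\one_{a_r}\rtimes\wh{\sigma_0}$. Here $a>a_2>\cdots$ are the repeated parts, and $\up(\sigma_0)$ consists of the other parts. By Frobenius reciprocity, $\one_a\otimes\dots\otimes\one_{a_r}\otimes\wh{\sigma_0}\le r(\pi)$. Since $a$ is not a part of $\up(\sigma_0)$, we can use (R4) to lower $p_{k-1},\dots,p_1$ by two, in this order. So a Jacquet module of $\pi$ contains a term with the sequence of exponents
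\[(-x_k,\ w_1,\dots,w_b,\ -x_{k-1},\dots,-x_1),\]
where every $w_i\ge-x_k+1$. The last $k-1$ entries are at most $-x_k-1$. Adjacent exponents $w,w'$ with $|w-w'|\ge2$ can be exchanged, since $\nu^w\times\nu^{w'}$ is irreducible. We obtain a term beginning with the decreasing sequence $(-x_k,\dots,-x_1)$. Thus $\tau\otimes\pi'\le r(\pi)$ for some $\pi'$ and a generic $\tau$ with these exponents.

By (R3), $\pi'$ has the infinitesimal parameter of the tempered parameter $\bigoplus_iS_{q_i}$, where
\[\uq=\begin{cases}[p_1-2,\dots,p_{k-1}-2,\ a,\ a-2,\ p_{k+2},\dots]&\text{if }a\ge2,\\ [p_1-2,\dots,p_{k-1}-2]&\text{if }a=1.\end{cases}\]
By the induction hypothesis and (R7), $\CC(\pi')$ contains an element $X'$ of type at least $d_{BV}(\uq)$. By Corollary \ref{cor cones}(b), the element $X_0=(e_k,X')$ lies in the closure of the orbit of a maximal $X\in\CC(\pi)$. For all $i$,
\begin{equation}\label{eq sandwich}
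D_i\le\kappa_i(X)\le\kappa_i(X_0)\le u_i:=s_i(\uq)-\theta_i(\uq)+2\min(i,k).
\end{equation}

Let $a=1$, so that $k=l(\up)-1$. Every $i<k$ is a break of both $\up$ and $\uq$, so $u_i=D_i$. For $i\ge k$ we have $u_i=\dim V=D_i$. Thus $X$ has type $d_{BV}(\up)$.

Let $a\ge2$. Then $s_i(\uq)+2\min(i,k)$ equals $s_i$ for $i\ne k$, and $s_k+2$ for $i=k$. Also $\theta_i(\uq)=\theta_i(\up)$ if $|i-k|\ge2$. Therefore
\[u_i=D_i\quad(|i-k|\ge2),\qquad u_{k\pm1}\le s_{k\pm1}\le D_{k\pm1}+1,\qquad u_k\le s_k+2 .\]
Suppose that $X$ is not of type $d_{BV}(\up)$. The index $j$ of Lemma \ref{lem isotropic} must then be $k$. So $k$ is orthogonal, $D_k=s_k$ and $\kappa_k(X)=s_k+2$. Since $p_k=p_{k+1}$,
\[4\ge\dim V_k(X)\ge2(s_k+2)-s_{k-1}-s_{k+1}=4 .\]
Hence $\kappa_{k\pm1}(X)=s_{k\pm1}$, and \eqref{eq sandwich} shows that $X$ and $X_0$ have the same type. They are then conjugate, because orbits in the boundary of an orbit have smaller dimension. But $V_k(X_0)$ contains a hyperbolic plane and $V_k(X)$ is anisotropic. This contradiction proves the proposition.
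\end{proof}

\subsection{Discriminants}
Several constituents of an induced representation may have the same geometric wavefront set. We separate them by rational orbits. For a nilpotent $X\in\fg_n$ and a symplectic $k\ge1$, put
\[\Delta_k(X)=\prod_{j>k,\ j\text{ orthogonal}}\det V_j(X)\ \in F^\times/F^{\times2}.\]
We show that this invariant is forced when $k$ is a break, and can be varied when $k$ is critical.

\begin{prop}\label{prop forced}
For each Jordan type $\mu$ of $\fg_n$ and each symplectic $k\ge1$, there is a square class $\gamma(\mu,k)$ with the following property. Suppose that $\pi$ is real unipotent, $d_{BV}(\up(\wh\pi))=\mu$, and $k$ is a break of $\up(\wh\pi)$. Then $\Delta_k(X)=\gamma(\mu,k)$ for all $X\in\CC(\pi)$ of type $\mu$.
\end{prop}

\begin{proof}
For any $X\in\fg_n$ of type $\mu$, consider
\[V^+=V\oplus(U_k\otimes F^2),\qquad \xi=X\oplus(e_k\otimes1)=(e_k,X),\]
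where $F^2$ is the symplectic plane. The group $\SL_2$ acts on $F^2$ and centralizes $\xi$. The isotypic part of $\fg_{n+k}$ for its standard representation is $V\otimes U_k\otimes F^2$. So, up to a scalar independent of $X$, the space $Q$ of Proposition \ref{prop equality}(b) is the nondegenerate quotient of $V\otimes U_k$ for the form $\langle(X\otimes1+1\otimes e_k)v,v'\rangle$. Thus
\[Q\cong\bigoplus_jV_j(X)\otimes Q_{j,k},\]
where $Q_{j,k}$ is independent of $X$ and has dimension $jk-\min(j,k)$.

The summands with $j$ symplectic are hyperbolic. For orthogonal $j$, the product $jk$ is even. Hence, up to a factor depending only on $\mu$ and $k$, the determinant of $Q$ is the product of $\det V_j(X)$ over the orthogonal $j$ with $\min(j,k)$ odd. If $\epsilon=-1$, these are the $j>k$. If $\epsilon=1$, they are the $j<k$, and the product over all orthogonal $j$ is determined by $\det V$ and $\mu$. In both cases, $\det Q/\Delta_k(X)$ and $\dim Q$ depend only on $V$, $\mu$ and $k$. It therefore suffices to prove that $\chi_Q=1$ for $X$ as in the statement.

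By Theorem \ref{thm upper}(b), $X\in\CC(J)$ for a real unipotent anti-tempered module $J$ with $\up_J=\up(\wh\pi)$. Take $J^+$ from Lemma \ref{lem raise}. Corollary \ref{cor cones} gives $\xi\in\CC(J^+)$. The partitions $\up_J$ and $\up_{J^+}$ have the same breaks and the same parities, hence the same $\theta_j$. By Lemma \ref{lem BV}(b), $d_{BV}(\up_{J^+})=\mu\sqcup[k,k]$, which is the type of $\xi$. So $\xi$ is maximal in $\CC(J^+)$, by Theorem \ref{thm upper}(a).

Proposition \ref{prop equality}(b) now gives $\tau\otimes\pi'\le r(J^+)$ with $\tau$ generic and $\omega_\tau=\chi_Q|\cdot|^{-\ex(\tau)}$. By Lemma \ref{lem exponents}, $\omega_\tau$ is positive. Hence $\chi_Q=1$.
\end{proof}

\begin{prop}\label{prop free}
Let $\pi_1$ be irreducible. Suppose that $\CC(\pi_1)$ contains an element of type $d_{BV}(\up^1)$, where all positive parts of $\up^1$ are good. Put
\[I=\one_{a_1}\times\dots\times\one_{a_r}\rtimes\pi_1,\qquad\up=\up^1\sqcup[a_1,a_1]\sqcup\dots\sqcup[a_r,a_r].\]
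Let a square class $\gamma_k$ be given for each critical index $k$ of $\up$. Then there is $X\in\CC(I)$ of type $d_{BV}(\up)$ with $\Delta_k(X)\ne\gamma_k$ for all critical $k$.
\end{prop}

\begin{proof}
We use induction on $r$. For $r=0$ there is no critical index, and nothing to prove. The cone $\CC(I)$ does not depend on the order of the $a_i$. So for any $a$ among them, we may write $I=\one_a\rtimes I'$ and $\up=\up'\sqcup[a,a]$. By Corollary \ref{cor cones}(c), $X'+\fn\subset\CC(I)$ for all $X'\in\CC(I')$.

Suppose that $\up$ has no critical index. Take $X'$ of type $d_{BV}(\up')$. The duality $d_{BV}$ turns inclusion of Levi subalgebras into induction of orbits (\cite[Proposition A2]{BV85}). So a nonempty Zariski open subset of the affine space $X'+\fn$ consists of elements of type $d_{BV}(\up)$. This subset has $F$-points, and we are done.

Otherwise, let $k$ be the smallest critical index, and take $a=p_k$. The critical indices of $\up'$ are the $j-2$ with $j>k$ critical for $\up$, together with $k$ if $a$ is a part of $\up'$. In the latter case $k+2$ is not critical for $\up$, so these indices are distinct. By induction, there is $X'\in\CC(I')$ of type $d_{BV}(\up')$ such that $\Delta_{j-2}(X')\ne\gamma_j$ for all critical $j>k$, and $\Delta_k(X')\ne\gamma_k$ if $a$ is a part of $\up'$.

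Let $c_j$ be the number of Jordan blocks of $X'$ of size at least $j$. By Lemma \ref{lem BV}(b), $c_j=p'_j+\theta_{j-1}(\up')-\theta_j(\up')$. As $k-1$ is an orthogonal break, $\theta_{k-1}(\up')=0$. It follows that $c_k\le a$, with equality exactly when $a$ is a part of $\up'$. It also follows that $c_{k-1}>a$ if $k\ge2$.

If $k\ge2$, choose an orthogonal decomposition $V_{k-1}(X')=A\oplus A'$ with $\dim A=a-c_k$. Note that $A'\ne0$. If $k=1$, let $A$ be any quadratic space of dimension $a-c_1$. Define $X$ by
\[
V_j(X)=\begin{cases}V_{j-2}(X')&j\ge k+2,\\ A&j=k+1,\\ 0&j=k,\\ A'&j=k-1,\\ V_j(X')&j\le k-2.\end{cases}
\]
The subspace $\bigoplus_{j>k}\ker e_j\otimes V_j(X)$ is isotropic of dimension $a$ and is killed by $X$. By \eqref{eq blocks}, $X$ induces $X'$ on the quotient of its orthogonal complement by it. So we may regard $X$ as an element of $X'+\fn\subset\CC(I)$.

The transpose of the type of $X$ is $[c_1,\dots,c_{k-1},a,a,c_k,c_{k+1},\dots]$. The sequence $(\theta_j(\up))$ arises from $(\theta_j(\up'))$ by inserting two zeros after the index $k-1$. So $X$ has type $d_{BV}(\up)$, by Lemma \ref{lem BV}(b). Moreover,
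\[\Delta_j(X)=\Delta_{j-2}(X')\quad(j\ge k+2),\qquad\Delta_k(X)=\Delta_k(X')\det A .\]
If $a$ is a part of $\up'$, then $A=0$ and we are done. If not, then $A\ne0$, and we claim that $\det A$ can take at least two values. For $k=1$ this is clear. For $k\ge2$, vary one vector of an orthogonal basis of $A$ in the plane that it spans with an anisotropic vector of $A'$. The claim follows, since a nondegenerate binary form over $F$ represents at least two square classes. So we can arrange that $\Delta_k(X)\ne\gamma_k$.
\end{proof}

\subsection{Proofs of the main results}\label{sec end}

\begin{proof}[Proof of Theorem \ref{thm formula}]
Put $\up=\up(\wh\pi)$ and $\mu=d_{BV}(\up)$. By (R2), the standard module of $\wh\pi$ can be written as
\[\delta(1,a_1)\nu^{t_1}\times\dots\times\delta(1,a_r)\nu^{t_r}\rtimes\sigma_1,\qquad t_i\ge0,\]
where $\sigma_1$ is irreducible and tempered, and the positive parts of $\up(\sigma_1)$ are good with multiplicity at most two. The duals of its constituents are the constituents of
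\[I=\one_{a_1}\nu^{t_1}\times\dots\times\one_{a_r}\nu^{t_r}\rtimes\wh{\sigma_1},\]
and $\CC(I)$ does not depend on the $t_i$. By Propositions \ref{prop good} and \ref{prop free}, there is $X\in\CC(I)$ of type $\mu$ with $\Delta_k(X)\ne\gamma(\mu,k)$ for every critical index $k$ of $\up$. Choose a constituent $\pi'$ of $I$ with $X\in\CC(\pi')$.

Suppose that $\pi'\ne\pi$. Then $\up'=\up(\wh{\pi'})>\up$ by (R6). Theorem \ref{thm upper} gives $\mu\le d_{BV}(\up')\le d_{BV}(\up)=\mu$. By Lemma \ref{lem critical}, some critical index $k$ of $\up$ is a break of $\up'$. Proposition \ref{prop forced} for $\pi'$ then gives $\Delta_k(X)=\gamma(\mu,k)$, a contradiction. Hence $X\in\CC(\pi)$. The last assertion of the theorem follows from Theorem \ref{thm upper}(b).
\end{proof}

\begin{thm}\label{thm main}
Let $G_n$ be the split group $\Sp_{2n}(F)$, $\SO_{2n+1}(F)$ or $\SO_{2n}(F)$, over any $p$-adic field. Let $\psi_0$ be basic, $\lambda=\lambda_{\psi_0}$ and $\OO'=d_{BV}(\OO_{\psi_0}^A)$. Then
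\[\Pi_{\psi_0}^{\mathrm{Weak}}=\bigcup_{\psi\in\Psi(G_n)_\lambda,\ d_{BV}(\OO_\psi^A)=\OO'}\Pi_\psi .\]
Every $\pi$ in this set is unitary and has $\WF(\pi)=\{\OO'\}$.
\end{thm}

\begin{proof}
The inclusion $\supset$ follows from (R5) and Theorem \ref{thm upper}(c). For the converse we argue as in \cite{LL23}. The parameter $\phi^0=\phi_{\wh{\psi_0}}$ is tempered, with infinitesimal parameter $\lambda$ and orbit $\OO_{\psi_0}^A$. Let $\pi\in\Pi_{\psi_0}^{\mathrm{Weak}}$. Then $\pi$ is real unipotent, and Theorem \ref{thm formula} gives $d_{BV}(\OO_{\phi_{\wh\pi}})\le\OO'$. The first part of (R7) gives the opposite inequality, so $\WF(\pi)=\{\OO'\}$.

By the second part of (R7), $\phi_{\wh\pi}=\phi_{\wh\psi}$ for some $\psi\in\Psi(G_n)_\lambda$, and then $d_{BV}(\OO_\psi^A)=\OO'$. By (R5), $\wh\pi\in\Pi_{\wh\psi}$. By \eqref{eq AZ}, $\pi\in\Pi_\psi$, so $\pi$ is unitary.
\end{proof}

\section{Generalized weak local Arthur packets and an example}\label{sec general}

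We first collect what is now known about the whole of Conjecture \ref{conj Jiang}.

\begin{cor}\label{cor Jiang}
Let $G_n$ be split. Both parts of Conjecture \ref{conj Jiang} hold for $\psi$ if $\psi|_{W_F}$ is trivial, or if $p>6n+3$.
\end{cor}

\begin{proof}
Part (i) is Theorem \ref{thm upper}(c). If $\psi|_{W_F}$ is trivial, choose $\pi$ with $\wh\pi\in\Pi_{\phi_{\wh\psi}}$. Then $\pi\in\Pi_\psi$, and $\WF(\pi)=\{d_{BV}(\OO^A_\psi)\}$ by Theorem \ref{thm formula}. If $p>6n+3$, then by \cite[Theorem 1.4(1)]{AC26} the orbit $d_{BV}(\OO^A_\psi)$ occurs in the character expansion of some $\pi\in\Pi_\psi$. It is maximal there by Part (i).
\end{proof}

For any infinitesimal parameter $\lambda$ and any geometric nilpotent orbit $\OO'$, Liu and Lo proposed the generalized weak local Arthur packet
\[\Pi^{\mathrm{Weak}}_{\OO',\lambda}=\bigcup_{\psi\in\Psi(G_n)_\lambda,\ d_{BV}(\OO^A_\psi)\le\OO'}\Pi_\psi .\]
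They described it by wavefront sets, assuming Conjecture \ref{conj Jiang} (\cite[Proposition 1.8]{LL23}). That assumption can now be dropped in the following cases.

\begin{prop}
Let $\Pi^{\mathrm{WF}}_{\OO',\lambda}=\{\pi\in\Pi(G_n)_\lambda\mid\WF(\pi)\le\OO'\}$.
\begin{enumerate}
\item[(a)] For quasi-split $G_n$ and any $p$, we have $\Pi^{\mathrm{Weak}}_{\OO',\lambda}\subset\Pi^{\mathrm{WF}}_{\OO',\lambda}$.
\item[(b)] Suppose that $G_n$ is split, and that $\lambda$ is a sum of characters $|\cdot|^x$ with $x\in\R$ or that $p>6n+3$. Then $\Pi^{\mathrm{Weak}}_{\OO',\lambda}$ is the union of all local Arthur packets contained in $\Pi^{\mathrm{WF}}_{\OO',\lambda}$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) follows from Theorem \ref{thm upper}(c). In (b), if $\Pi_\psi\subset\Pi^{\mathrm{WF}}_{\OO',\lambda}$, then $\lambda_\psi=\lambda$, and Corollary \ref{cor Jiang} gives $d_{BV}(\OO_\psi^A)\le\OO'$.
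\end{proof}

We end with an example that shows the role of the discriminants. For large $p$, this weak packet is described in \cite{GO24}.

\begin{exmp}
Let $G_n=\Sp_8(\mathbb Q_2)$, and let $\psi_0$ be basic with partition $[5,3,1]$. Then $\OO'=[2^4]$. The rational orbits in $\OO'$ correspond to the $16$ quadratic spaces $V_2(X)$ of dimension four over $\mathbb Q_2$. The weak packet has five members. Four of them are the duals of the discrete series with parameter $S_5\oplus S_3\oplus S_1$. The fifth, $\pi$, is the dual of the representation with parameter
\[|\cdot|^{1/2}\otimes S_4\ \oplus\ |\cdot|^{-1/2}\otimes S_4\ \oplus\ S_1 .\]

The index $k=1$ is a symplectic break of $[5,3,1]$, and the space $Q$ is similar to $V_2(X)$. By the proof of Proposition \ref{prop forced}, the cones of the first four members meet $\OO'$ only in the two orbits of trivial discriminant.

The same index is critical for $[4,4,1]$. The cone of $\one_4\nu^{1/2}\rtimes1$ contains all $16$ orbits, and by (R6) and (R7) its constituents other than $\pi$ are among the first four members. Hence $\CC(\pi)$ contains all $14$ orbits of nontrivial discriminant.
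\end{exmp}

\end{document}
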